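\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}

\title{Two-colorings without large monochromatic Hilbert cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hilbert cube number $h(k,r)$ is the least $n$ for which every $r$--coloring of $[n]$ has a monochromatic translate of the set of subset sums of some $k$ distinct integers. Balogh, Lavrov, Shakan and Wagner proved that $h(k,4)\ge\min\{W(\lfloor ck^2\rfloor,2),2^{k^{2.5-\epsilon}}\}$, where $W$ is the van der Waerden number.

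We remove the dependence on $W$, use only two colors, and replace $2.5$ by an exponent tending to infinity. For an absolute $c>0$ and all large $k$,
$$h(k,2)> 2^{k^{c\log\log\log k}}.$$
More generally, we color an interval of this length, with $c$ depending on $\epsilon$, with $k^{1/2-\epsilon}$ colors so that every affine $k$--cube receives every color.
\end{abstract}

\maketitle

\section{Introduction}

The objects studied in this paper go back to one of the earliest results of Ramsey theory.

\begin{defn}
An \emph{affine $k$--cube}, or \emph{Hilbert cube}, is a set
\begin{equation}\label{cube}
\{x_0+t_1a_1+\dots+t_ka_k: t\in\{0,1\}^k\},
\end{equation}
where $x_0\in\Z$ and the \emph{generators} $a_1,\dots,a_k$ are distinct integers.
\end{defn}

\begin{theorem}[Hilbert \cite{Hi}, 1892]
If $n$ is large enough in terms of $k$ and $r$, then every $r$--coloring of $[n]$ has a monochromatic affine $k$--cube.
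\end{theorem}

Write $h(k,r)$ for the least such $n$. It is known that
\begin{equation}\label{known}
r^{ck^2}\le h(k,r)\le O(r)^{2^k}.
\end{equation}
The upper bound is Szemer\'edi's cube lemma \cite{Sz}. The lower bound is due to Conlon, Fox and Sudakov \cite{CFS}, following Erd\H os and Spencer \cite{ES}. It comes from a random coloring, and by work of Hegyv\'ari \cite{He} a random two-coloring cannot do better.

Let $W(k,r)$ be the least $n$ for which every $r$--coloring of $[n]$ has a monochromatic $k$--term arithmetic progression (AP). An AP with $\binom{k+1}2+1$ terms is an affine $k$--cube, so $h(k,r)\le W(\binom{k+1}2+1,r)$. Our starting point is the following partial converse.

\begin{theorem}[Balogh--Lavrov--Shakan--Wagner \cite{BLSW}]\label{old}
For each $\epsilon>0$ there is $c>0$ such that, for $k\geq 3$,
$$h(k,4)\ge\min\{W(\lfloor ck^2\rfloor,2),2^{k^{2.5-\epsilon}}\}.$$
\end{theorem}

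Lower bounds for $W$ have since improved. Fox and Hunter \cite{FH} showed that $W(k,3)$ grows superexponentially, Campos, Fox and Schildkraut \cite{CaFS} improved the bound for two colors, and a preprint of OpenAI \cite{OAI} gives $W(k,2)>k^{ck}$. With Theorem~\ref{old}, the last result yields $h(k,4)\ge2^{ck^2\log k}$. For two colors we know of no improvement on the lower bound in \eqref{known}. Our main result shows that $\log h(k,2)$ outgrows every power of $k$.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for all sufficiently large $k$,
$$h(k,2)>2^{k^{c\log\log\log k}}.$$
\end{theorem}

Thus $[N]$ has a two-coloring in which all monochromatic cubes have dimension $(\log N)^{o(1)}$. We prove a stronger statement, in which generators may repeat and every cube must meet many colors.

\begin{theorem}\label{poly}
Let $0<\epsilon<1/2$, let $k$ be sufficiently large in terms of $\epsilon$, and let
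$$N\le 2^{k^{(\epsilon/30)\log\log\log k}}.$$
Then $[N]$ has a coloring with $\lfloor k^{1/2-\epsilon}\rfloor$ colors such that every subset of $[N]$ of the form \eqref{cube}, with $a_1,\dots,a_k$ nonzero but not necessarily distinct, contains all the colors.
\end{theorem}

An affine $k$--cube has at least $k-1$ nonzero generators. So Theorem~\ref{main} follows, with $c=1/100$, by applying Theorem~\ref{poly} to $k-1$ and $\epsilon=1/3$ and merging the colors into two classes. Taking equal generators gives the same bound for $W(k,2)$, which rules out Graham's conjecture $W(k,2)<2^{k^2}$ (see \cite{BLSW}). We do not reach the upper bound in \eqref{known}, and we leave open whether $h(k,2)$ is doubly exponential.

The proof of Theorem~\ref{old} takes the product of two colorings. A random one destroys the cubes with many elements, and an AP--avoiding one destroys the rest. With two colors, a single construction must do both jobs. We give each integer $x$ a \emph{label}, which records the approximate position of a unipotent matrix $g(x)$ modulo integer matrices, and we color the labels at random. Cubes of small dimension produce few patterns of labels, regardless of $N$. It therefore suffices to choose $g$ so that every $k$--cube contains a cube of small dimension with many labels.

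Our choice of $g$ is a matrix version of the constructions of Behrend \cite{Be} and Rankin \cite{Ra}, in which a number is repeatedly split into digits and replaced by the sum of their squares. To treat cubes as well as APs, we replace this sum by the trace of a high power of the Hankel matrix of the digits. Several other ingredients have precedents. Green \cite{Gr} used colorings pulled back from random sets in a torus. The passage to small subcubes is an analogue of the input reduction lemma of Chattopadhyay, Goodman and Gurumukhani \cite{CGG}, and Lemma~\ref{factor} is modeled on the factorization theorem of Green and Tao \cite{GT}. Simulating formulas by matrices is familiar from complexity theory \cite{BC}, and Lemma~\ref{trace} uses the displacement rank of Kailath, Kung and Morf \cite{KKM}. The main results we quote are hypercontractivity and a polynomial Littlewood--Offord theorem of Meka, Nguyen and Vu \cite{MNV}.

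\section{Set-up and the random coloring of labels}

Fix $\epsilon$ and assume throughout that $k$ is sufficiently large. Let $D$ be the power of two with $k^{\epsilon/20}\le D<2k^{\epsilon/20}$, and put
\begin{gather*}
s=\big\lfloor\exp\sqrt{\log\log k}\big\rfloor,\qquad m=\lfloor\log_2\log_{16}s\rfloor,\qquad \ell=\lceil10(\log k)^2\rceil,\\
K=k^{1/2-\epsilon}D^{11},\qquad L=2^{D^5},\qquad \eta=2^{-2D^2}.
\end{gather*}
Logarithms without a base are natural. Since $m\ge\frac23\log\log\log k$, we have $N\le2^{D^m}$.

The symbol $\Lambda$ stands for $(\log k)^{s^C}$, where $C$ is an absolute constant that may change between occurrences. Thus $\Lambda=k^{o(1)}$, which is smaller than any fixed positive power of $D$. We freely use the estimates $\Lambda^{s^{O(1)}}\le\Lambda$ and $k^{s^{O(1)}}\le2^\Lambda$.

For $V\subseteq[k]$ consider the rings
$$\cB=\R[t_i:i\in V]/(t_i^2-t_i),\qquad \cA=\R[t_i:i\in V]/(t_i^2).$$
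The first is the ring of functions on $\{0,1\}^V$. We write elements of both rings as multilinear polynomials, with $t_S=\prod_{i\in S}t_i$. For a polynomial, or a matrix of polynomials, $\|\cdot\|$ is the sum of the absolute values of all coefficients. This norm is submultiplicative. We say \emph{integral} when all coefficients are integers. To \emph{delete} a variable is to set it to zero and remove it from $V$. Deletion is a ring homomorphism that preserves integrality and does not increase norms.

\begin{defn}
A \emph{weighted set} is a finite set $I$, partitioned into blocks, with a function $w:I\to\{0,\dots,s\}$. Write $u\succ v$ if $u,v$ lie in the same block and $w(u)>w(v)$. An $I\times I$ matrix $1+Y$ is \emph{unipotent} if $Y_{uv}=0$ unless $u\succ v$. Over $\cB$ we also require $\deg Y_{uv}\le w(u)-w(v)$, and over $\cA$ we require $Y_{uv}$ to be homogeneous of degree $w(u)-w(v)$. A \emph{curve} is a unipotent matrix $g(x)$ with entries $c_{uv}x^{w(u)-w(v)}$ for $u\succ v$, where $c_{uv}\in\R$.
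\end{defn}

Over each of $\R$, $\cB$ and $\cA$, the unipotent matrices form a group, with $(1+Y)^{-1}=\sum_{j=0}^s(-Y)^j$. Over $\cA$ we call this group $G$, its subgroup of integral matrices $\Gamma$, and we put
$$\cN(\beta)=\{1+Y\in G:\|Y\|\le\beta\}.$$
If $g$ is a curve and $d\in\cA$ is a linear form, then $g(d)\in G$.

A unipotent matrix can be \emph{reduced}: after right multiplication by an integral unipotent matrix, all coefficients of its off-diagonal entries lie in $[0,1)$. Indeed, subtracting an integral multiple of column $u$ from column $v$ corrects the entry $(u,v)$, and otherwise changes only entries $(u',v)$ with $u'\succ u$. So we may correct the entries in increasing order of $w(u)-w(v)$. The reduced matrix is unique, as one sees by considering a nonzero off-diagonal entry of least weight difference in an integral matrix relating two of them.

The following lemma is proved in Sections~\ref{sec:curve} and~\ref{sec:hankel}.

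\begin{lemma}\label{curve}
There is a curve $g$ on a weighted set with $|I|\le D^2$ with the following property. If $V\subseteq[k]$ and $d=\sum_{i\in V}d_it_i\in\cA$ is integral, with
$$\|d\|\le2^{D^{m+1}}\qquad\text{and}\qquad g(d)\in\cN(\eta)\Gamma,$$
then at most $D^6$ of the $d_i$ are nonzero.
\end{lemma}

Fix such a curve. For $x\in\Z$, let $\phi(x)$ be the reduction of the real matrix $g(x)$. The \emph{label} of $x$ is
$$\Phi(x)=\big(\lfloor L\phi(x)_{uv}\rfloor\big)_{u\succ v}.$$
A \emph{pattern} is a function on $\{0,1\}^\ell$ of the form $\tau\mapsto\Phi(x_0+\tau\cdot a)$, with $x_0\in\Z$ and $a\in\Z^\ell$.

\begin{lemma}\label{patterns}
There are at most $2^{D^{10}}$ patterns.
\end{lemma}

\begin{proof}
View $g(x_0+\tau\cdot a)$ as a unipotent matrix over the ring $\cB$ in $\ell$ variables, and let $\tilde g$ be its reduction. It is described by $n\le D^4(\ell+1)^s\le\Lambda D^4$ coefficients in $[0,1)$. For each $\tau$ we have $\phi(x_0+\tau\cdot a)=\tilde g(\tau)\gamma$, where $\gamma$ is the unique integer unipotent matrix for which the product is reduced. Multiplying by $\tilde g(\tau)^{-1}$ shows that $\|\gamma\|\le2^\Lambda$.

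Hence the pattern is determined by the signs of the numbers $L(\tilde g(\tau)\gamma)_{uv}-j$, over all $\tau$, all integer unipotent $\gamma$ with $\|\gamma\|\le2^\Lambda$, all $u\succ v$ and all $0\le j\le L$. These are fixed affine functions of the $n$ coefficients, and their number is $J\le2^{\Lambda D^4}L\le2^{2D^5}$. An arrangement of $J$ hyperplanes in $\R^n$ has at most $(2J+1)^n\le2^{D^{10}}$ faces.
\end{proof}

\begin{corollary}\label{random}
The labels can be colored with $\lfloor k^{1/2-\epsilon}\rfloor$ colors so that every pattern with more than $K$ distinct labels contains all the colors.
\end{corollary}

\begin{proof}
Color the labels independently and uniformly. A given pattern of this kind misses some color with probability at most $k\exp(-D^{11})$. Now apply Lemma~\ref{patterns} and the union bound.
\end{proof}

\section{Cubes with few labels}

By Corollary~\ref{random}, we need only exclude cubes that are poor in the following sense.

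\begin{defn}
A \emph{subcube} of $\{0,1\}^V$ is the image of a map $\{0,1\}^\ell\to\{0,1\}^V$ each of whose coordinates has the form $0$, $\tau_j$ or $1-\tau_j$. A labeling of $\{0,1\}^V$ is \emph{poor} if it takes at most $K$ values on every subcube.
\end{defn}

A poor labeling stays poor when variables are deleted.

\subsection{Results concerning polynomials on the Boolean cube}

We quote two theorems.

\begin{theorem}[Hypercontractivity, see {\cite[Chapters 9--11]{OD}}]\label{hyper}
\leavevmode
\begin{enumerate}
\item Let $f$ be a multilinear polynomial of degree at most $e$, with complex coefficients, in independent uniform signs or independent standard Gaussians. Then $\|f\|_{L^p}\le(p-1)^{e/2}\|f\|_{L^2}$ for $p\ge2$.
\item Let $t,t'$ be uniform in $\{0,1\}^V$, with the pairs $(t_i,t_i')$ independent and each of correlation $\kappa$. If $E\subseteq\{0,1\}^V$ has density $\mu$, then $\Pr(t,t'\in E)\le\mu^{2/(1+|\kappa|)}$.
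\end{enumerate}
\end{theorem}

\begin{theorem}[Meka--Nguyen--Vu, Theorem 1.6 in \cite{MNV}]\label{LO}
Let $f$ be a real multilinear polynomial of degree $e$ in independent uniform signs. Suppose that $n\ge2$ monomials of degree $e$, on pairwise disjoint sets of variables, have coefficients of absolute value at least $1$, and that $n$ is the largest such number. Then $f$ lies in any given interval of length $1$ with probability at most $\exp(O(e^2(\log\log n)^2))/\sqrt n$.
\end{theorem}

Call a label \emph{heavy} if its class has density at least $1/k$ in $\{0,1\}^V$, and call the points of that class heavy too.

\begin{lemma}\label{sample}
For a poor labeling, the points that are not heavy have density less than $2^{-s}$, and some class has density at least $1/(6K)$. Moreover, there are $\lceil3\log k\rceil$ subcubes whose union meets every heavy class.
\end{lemma}

\begin{proof}
Form a random subcube by choosing each coordinate independently and uniformly among the $2\ell$ functions $\tau_j,1-\tau_j$. Let $E$ have density $\mu\ge1/k$, and let $X$ count the $\tau$ that are mapped into $E$. Then $\E X=2^\ell\mu$. The images of $\tau$ and $\tau'$ are distributed as in Theorem~\ref{hyper}(2), with $\kappa=\ell^{-1}\sum_j(-1)^{\tau_j+\tau_j'}$. Therefore
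$$\frac{\E X^2}{(\E X)^2}\le\E_{\tau,\tau'}\,k^{2|\kappa|}\le2\exp\big(2(\log k)^2/\ell\big)<3,$$
and the subcube meets $E$ with probability at least $1/3$.

Since the labeling is poor, there are at most $3K$ disjoint unions of classes with density at least $1/k$. In particular there are at most $3K$ heavy labels. The other classes can be grouped into sets of density in $[1/k,2/k)$ and one remainder of density below $1/k$. Their total density is thus at most $(6K+1)/k<2^{-s}$. This gives the first two claims. Finally, $\lceil3\log k\rceil$ independent subcubes miss some heavy class with probability at most $k(2/3)^{3\log k}<1$.
\end{proof}

The next lemma says that a polynomial which is almost determined modulo $1$ by a poor labeling is almost rational.

\begin{lemma}\label{rational}
Fix a poor labeling and $\delta>0$. Let $P\in\cB$ have degree at most $s$, and suppose $P(t)-P(t')$ is within $\delta$ of an integer whenever $t,t'$ have the same label. Then there is a positive integer $q\le2^\Lambda$ such that, after deleting at most $s^2K^2D$ variables,
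$$qP=P_0+P_1,\qquad P_0\text{ is integral},\qquad\|P_1-P_1(0)\|\le2^\Lambda\delta.$$
\end{lemma}

\begin{proof}
On each subcube from Lemma~\ref{sample}, $P$ is a polynomial of degree at most $s$ in $\tau$. These polynomials have at most $\Lambda$ coefficients in total. Put $\theta=k^{-5s^2}$. By Dirichlet's theorem there is a positive integer $q\le2^\Lambda$ such that $q$ times each coefficient is within $\theta$ of an integer. If $q\delta>\theta$, then $\delta\ge2^{-\Lambda}$ and the conclusion is trivial. So we may assume that $qP$ is within $\Lambda\theta$ of an integer at every heavy point.

Suppose a polynomial of degree at most $e\le s$ is within $\theta'$ of an integer at every heavy point. For $|S|=e$, the variables outside $S$ can be fixed so that all $2^e$ resulting points are heavy. The alternating sum over these points is the coefficient of $t_S$, which is therefore within $2^e\theta'$ of an integer. So the part of degree $e$ is within $(2k)^s\theta'$ in norm of an integral polynomial. Removing it leaves a polynomial that is within $k^{2s}\theta'$ of an integer at heavy points. Applying this for $e=s,\dots,0$ gives
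$$qP=P_0+P_1,\qquad P_0\text{ integral},\qquad\|P_1\|\le\Lambda k^{2s(s+1)}\theta\le1/4.$$
Consequently the real function $P_1$ varies by at most $q\delta$ on each class.

Now suppose a polynomial of degree $e$, with $1\le e\le s$, varies by at most $\delta'$ on each class. By Lemma~\ref{sample} it lies in an interval of length $\delta'$ with probability at least $1/(6K)$. Passing to $\pm1$ variables divides its top coefficients by $2^e$. Since $\Lambda/\sqrt{K^2D}<1/(6K)$, Theorem~\ref{LO} shows that there are fewer than $K^2D$ disjoint monomials of degree $e$ with coefficients of absolute value at least $2^e\delta'$. Delete the variables of a maximal such family. The part of degree $e$ then has norm at most $(2k)^s\delta'$, and the rest varies by at most $k^{2s}\delta'$ on each class. Starting with $P_1$ and applying this for $e=s,\dots,1$ proves the lemma.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{poly}}

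We apply Lemma~\ref{rational} to the entries of $g$ in turn.

\begin{lemma}\label{factor}
Let $x_0\in\Z$ and $a\in\Z^k$, and suppose the labeling $t\mapsto\Phi(x_0+t\cdot a)$ of $\{0,1\}^k$ is poor. Then there are $V\subseteq[k]$ with $|V|\ge k/2$ and a positive integer $q\le L$ such that
$$g\Big(q\sum_{i\in V}a_it_i\Big)\in\cN(\eta)\Gamma.$$
\end{lemma}

\begin{proof}
We construct a factorization $g(x_0+t\cdot a)=\sigma\gamma$ into unipotent matrices over $\cB$, deleting variables as we go. After step $e$, the entries with $1\le w(u)-w(v)\le e$ are defined and satisfy the corresponding equations. Moreover, for some $Q_e\le2^{\Lambda D^4}$ and some positive integer $q_e\le Q_e$,
\begin{itemize}
\item $q_e\gamma_{uv}$ is integral,
\item $\sigma_{uv}(0)\in[0,1)$ and $\|\sigma_{uv}-\sigma_{uv}(0)\|\le Q_e/L$.
\end{itemize}
Start with $q_0=Q_0=1$.

Let $u\succ v$ with $w(u)-w(v)=e$. We must split
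$$P=g(x_0+t\cdot a)_{uv}-\sum_{u\succ u'\succ v}\sigma_{uu'}\gamma_{u'v},$$
which has degree at most $e$, as $\sigma_{uv}+\gamma_{uv}$. Restrict all matrices to the indices $u,v$ and the $u'$ with $u\succ u'\succ v$; this respects products. Let $\sigma',\gamma'$ consist of the entries already defined, with $0$ in position $(u,v)$. Then $g=(\sigma'+PE_{uv})\gamma'$, where $E_{uv}$ is a matrix unit.

At each point $t$ we also have $g=\phi\gamma''$, where $\phi=\phi(x_0+t\cdot a)$ and $\gamma''$ is an integer matrix. So $\phi^{-1}(\sigma'+PE_{uv})=\gamma''(\gamma')^{-1}$, and the $(u,v)$ entry gives
$$P(t)+(\phi^{-1}\sigma')_{uv}\in q_{e-1}^{-s}\Z.$$
On each class, the entries of $\phi$ vary by at most $1/L$, so the second term varies by at most $2^\Lambda Q_{e-1}/L$. Hence Lemma~\ref{rational} applies to $q_{e-1}^sP$ with $\delta=2^\Lambda Q_{e-1}^{s+1}/L$, and supplies an integer $q_{uv}\le2^\Lambda$. Dividing the resulting decomposition by $q_{e-1}^sq_{uv}$, and moving an integer between the constant terms, defines $\sigma_{uv}$ and $\gamma_{uv}$.

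We may take $q_e=q_{e-1}^s\prod q_{uv}$, the product being over the pairs treated in this step, and $Q_e=2^{\Lambda D^4}Q_{e-1}^{s+1}$. This $\Lambda$ does not depend on $e$, so the bound $Q_e\le2^{\Lambda D^4}$ holds for all $e\le s$ with a larger $\Lambda$. In total we delete at most $s^2K^2D^5=s^2k^{1-2\epsilon}D^{27}\le k/2$ variables.

Keeping only the part of degree $w(u)-w(v)$ in each entry is a homomorphism from unipotent matrices over $\cB$ to $G$. Apply it to the factorization, and then apply the automorphism $t_i\mapsto qt_i$ of $\cA$, where $q=q_s$. The matrix $g(x_0+t\cdot a)$ becomes $g(q\sum a_it_i)$, and $\gamma$ becomes integral. The image of $\sigma$ differs from $1$ by at most $D^4q^sQ_s/L\le2^{\Lambda D^4-D^5}\le\eta$ in norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Color the labels as in Corollary~\ref{random}, and give each $x\in[N]$ the color of $\Phi(x)$. Consider a set \eqref{cube} inside $[N]$, with $0<|a_i|\le N$ for all $i$. If its labeling were poor, Lemma~\ref{factor} would give an integral linear form $d$ with at least $k/2>D^6$ nonzero coefficients, such that $g(d)\in\cN(\eta)\Gamma$ and $\|d\|\le LkN\le2^{D^{m+1}}$. This contradicts Lemma~\ref{curve}.

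So some subcube carries more than $K$ labels. On it, $x_0+t\cdot a$ is an affine function of $\tau$ with integer coefficients. Its labels therefore form a pattern, and they include every color.
\end{proof}

\section{Curves that stay away from integral matrices}\label{sec:curve}

We now construct the curve in Lemma~\ref{curve}. Throughout this section $d\in\cA$ is a linear form. None of the curves we build depends on $d$ or on $V$.

\begin{defn}
An $r\times r'$ \emph{encoder} of \emph{degree} $e\geq1$ is a curve $g$ on a weighted set with one block, together with a partition $I=R\cup M'\cup M''\cup C$. Here $R$ consists of $r$ indices of weight $e$, $C$ consists of $r'$ indices of weight $0$, and the indices of $M=M'\cup M''$ have weights strictly between $0$ and $e$. Its \emph{size} is $|M|$.
\end{defn}

For an $r\times r'$ matrix $Z$ whose entries are homogeneous of degree $e$, let $[Z]\in G$ be the identity matrix with $Z$ inserted in position $R\times C$. This element is central in $G$, and $[Z][Z']=[Z+Z']$. Put
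$$H=\{1+Y\in G: Y_{uv}=0\text{ unless }u\in M'\text{ or }v\in M''\}.$$
This is a subgroup. Indeed, if $Y_{uu'}Y'_{u'v}\ne0$ and $u\notin M'$, then $u'\in M''$, and hence $v\in M''$.

We say that $g$ \emph{encodes $Z$ with error $\beta$} if
$$g(d)\in\cN(\beta)\,[Z]\,H\,\Gamma.$$
For a positive integer $b$, it \emph{encodes $Z$ at scale $b$} if $\|Z\|\le1$ and it encodes $2^{-b}Z$ with error $2^{-10b}$. Both properties survive the deletion of variables. Since $[Z]$ is central, the first depends only on $Z$ modulo integral matrices.

\begin{lemma}\label{read}
Let $|I|\le k$. If $g$ encodes $Z$ with error $\beta\le1$ and $g(d)\in\cN(\eta)\Gamma$, then $Z$ is within $2^\Lambda(\beta+\eta)$ in norm of an integral matrix.
\end{lemma}

\begin{proof}
Comparing the two factorizations gives $\nu[Z]h\in\Gamma$ for some $\nu\in\cN(2\beta+2\eta)$ and $h\in H$. We may reduce the coefficients of $Z$ modulo $1$. We may also assume that $h$ is reduced, since the necessary column operations lie in $H\cap\Gamma$. Then $\|[Z]h\|\le2^\Lambda$, so $[Z]h$ is within $2^\Lambda(\beta+\eta)$ of an integral matrix. Its $R\times C$ part is $Z$.
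\end{proof}

Encoders can be added and multiplied. It is essential that multiplication by integer matrices, however large their entries, does not increase the size.

\begin{lemma}\label{operations}
\leavevmode
\begin{enumerate}
\item Let $g_1,\dots,g_j$ be encoders of degree $e$ and sizes $n_i$, and let $A_i,B_i$ be integer matrices of compatible shapes. There is an encoder $g$ of degree $e$ and size $\sum n_i$ with the following property. If each $g_i$ encodes $Z_i$ with error $\beta_i$, then $g$ encodes $\sum A_iZ_iB_i$ with error $\sum(1+\|A_i\|)(1+\|B_i\|)\beta_i$.
\item Let $b\ge2$, and let $g_1,g_2$ be $r\times r'$ and $r'\times r''$ encoders of sizes $n_1,n_2$ and degrees $e_1,e_2$, where $e_1+e_2\le s$. There is an encoder $g$ of degree $e_1+e_2$ and size $n_1+n_2+2r'$ with the following property. If $g_1,g_2$ encode $Z_1,Z_2$ at scale $11b$, then $g$ encodes $Z_1Z_2$ at scale $b$.
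\end{enumerate}
\end{lemma}

\begin{proof}
In each case we define a homomorphism $(1+Y_i)_i\mapsto1+Y$ from $\prod G_i$ to $G$. The entries of $Y$ will be integer linear combinations of entries of the $Y_i$ with the same weight difference. The same formula then defines a curve $g$ from the curves $g_i$, and $\prod\Gamma_i$ is mapped into $\Gamma$.

(1) Let $M'$ and $M''$ be the disjoint unions of the $M_i'$ and of the $M_i''$. The nonzero parts of $Y$ are
\begin{align*}
Y_{RM_i}&=A_i(Y_i)_{R_iM_i},& Y_{M_iM_i}&=(Y_i)_{M_iM_i},\\
Y_{M_iC}&=(Y_i)_{M_iC_i}B_i,& Y_{RC}&=\textstyle\sum_iA_i(Y_i)_{R_iC_i}B_i.
\end{align*}
The map $(Y_i)_i\mapsto Y$ respects sums and products, so we have a homomorphism. It sends $\prod H_i$ into $H$ and $([Z_i])_i$ to $[\sum A_iZ_iB_i]$. Finally, $\|Y\|\le\sum(1+\|A_i\|)(1+\|B_i\|)\|Y_i\|$.

(2) Put $\lambda=2^{21b}$. Raise all weights of $g_1$ by $e_2$. Discard $C_1$ and $R_2$, and introduce two sets $X',X''$, each with $r'$ indices of weight $e_2$. Let
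$$R=R_1,\qquad M'=M_1'\cup M_2'\cup X',\qquad M''=M_1''\cup M_2''\cup X'',\qquad C=C_2.$$
Form $\tilde Y_1$ from $Y_1$ by copying its columns $C_1$ to $X'$ with factor $-1$ and to $X''$ with factor $\lambda$. Form $\tilde Y_2$ from $Y_2$ by copying its rows $R_2$ to $X'$ with factor $\lambda$ and to $X''$ with factor $1$. The other entries of $Y_1,Y_2$ stay in place, and all remaining entries are zero. Let $Y=\tilde Y_1+\tilde Y_2$.

Each map $Y_i\mapsto\tilde Y_i$ respects products. Also $\tilde Y_2\tilde Y_1=0$ because of the weights, and $\tilde Y_1\tilde Y_2=0$ because the contributions of $X'$ and $X''$ cancel. So we have a homomorphism. It sends $H_1\times H_2$ into $H$, and $\cN(2^{-110b})\times\cN(2^{-110b})$ into $\cN(2^{-88b})$.

Put $U_i=2^{-11b}Z_i$. The image of $([U_1],[U_2])$ is $1+S+T$, where the nonzero parts of $S$ and $T$ are
$$S_{RX'}=-U_1,\qquad S_{X''C}=U_2,\qquad T_{RX''}=\lambda U_1,\qquad T_{X'C}=\lambda U_2.$$
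The only nonzero part of $ST$ is $-\lambda U_1U_2$, in position $R\times C$. Therefore
$$1+S+T=(1+S)\,[\lambda U_1U_2]\,(1+T).$$
Here $1+T\in H$, $\|S\|\le2\cdot2^{-11b}$ and $\lambda U_1U_2=2^{-b}Z_1Z_2$. The total error is at most $3\cdot2^{-11b}\le2^{-10b}$.
\end{proof}

By a \emph{Hankel matrix} we mean a matrix $Z=(z_{i+j})_{0\le i,j<D}$. Encoding the $D$ diagonal entries of $Z^p$ separately would multiply the size by $D$, which we cannot afford. The Hankel structure lets us encode their sum much more cheaply.

\begin{lemma}\label{trace}
Let $g$ be a $D\times D$ encoder of degree $e$ and size $n$, and let $p\ge2$ be a power of two with $pe\le s$. Let $b\ge D^2$ be an integer and put $b^+=\lfloor b/(4p^4)\rfloor$. There is a $1\times1$ encoder $g^+$ of degree $pe$ and size at most $6p^2(n+D)$ with the following property. If $g$ encodes a Hankel matrix $Z$ with error $2^{-20b}$, and $\|Z\|\le2^{-b}$, then $g^+$ encodes $\tr\tilde Z^p$ at scale $b^+$, where $\tilde Z=2^bD^{-4}Z$.
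\end{lemma}

\begin{proof}
Let $\mathbf e_0,\dots,\mathbf e_{D-1}$ be the standard basis, with $\mathbf e_{-1}=\mathbf e_D=0$. Define $S\mathbf e_i=\mathbf e_{i+1}$ and $T\mathbf e_i=i\mathbf e_{i-1}$. For even $j$ put $S_j=S$ and $E_j=\mathbf e_0\mathbf e_0^\top$. For odd $j$ put $S_j=S^\top$ and $E_j=\mathbf e_{D-1}\mathbf e_{D-1}^\top$. Comparing entries gives
$$TS-ST=1-DE_1,\qquad S_jZ-ZS_{j+1}=S_jZE_j-E_jZS_{j+1}$$
for every Hankel matrix $Z$. Telescoping $SZ^p-Z^pS$, we get
\begin{align*}
\tr Z^p&=D\tr(E_1Z^p)+\tr\big(T(SZ^p-Z^pS)\big)\\
&=D\tr(E_1Z^p)+\sum_{j=0}^{p-1}\tr\big(TZ^j(S_jZE_j-E_jZS_{j+1})Z^{p-1-j}\big).
\end{align*}
Each of the $2p+1$ terms contains a factor $\mathbf e\mathbf e^\top$. By cyclicity of the trace, each is a $1\times1$ product of $p$ matrices of the form $AZB$. Here $A,B$ are fixed integer matrices of norm at most $D^2$, with at most $D$ rows and columns.

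Apply this identity to $\tilde Z$, and put $b_1=2b^+11^{\log_2p}\le b/2$. Each factor $A\tilde ZB$ has norm at most $1$, and $2^{b-b_1}D^{-4}$ is an integer. So Lemma~\ref{operations}(1) encodes $2^{-b_1}A\tilde ZB$ with error at most $4\cdot2^{b-20b}\le2^{-10b_1}$. That is, each factor is encoded at scale $b_1$.

Multiply the factors along a balanced binary tree, using Lemma~\ref{operations}(2). This encodes each of the $2p+1$ products at scale $2b^+$, with size at most $p(n+2D)$. Finally, add the products with coefficient $2^{b^+}$, using Lemma~\ref{operations}(1). The result encodes $2^{-b^+}\tr\tilde Z^p$ with error at most $4(2p+1)2^{-19b^+}\le2^{-10b^+}$, and $\|\tr\tilde Z^p\|\le1$.
\end{proof}

Behrend's argument uses the fact that a small sum of squares of real numbers has small terms. In $\cA$ every variable squares to zero, so we need a substitute. It is proved in the next section.

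\begin{lemma}\label{positive}
Let $e\geq1$ and $p=16e$, with $pe\le s$, and let $\delta>0$. Let $Z$ be a Hankel matrix over $\cA$ whose entries are homogeneous of degree $e$. If $\|Z\|\le1$ and $\|\tr Z^p\|\le\delta$, then after deleting at most $D^5$ variables we have $\|Z\|\le2^\Lambda\delta^{1/(2p)}$.
\end{lemma}

We can now run the iteration. Each level multiplies the available scale by $D/4$, but multiplies the number of indices only by $\Lambda_0:=s^9\log k$.

\begin{lemma}\label{iterate}
Let $j\ge0$ and $D\le b\le D^2(D/4)^j$ be integers. Let $g$ be a $1\times1$ encoder of size $n$ and degree $e$, where $e$ is a power of two, $(16e)^{2^j}\le s$ and $\Lambda_0^{j+1}(n+D)\le D^2$. There is a family $\mathcal F$ of encoders, with at most $\Lambda_0^{j+1}(n+D)$ indices in total, such that the following holds.

If $g$ encodes $y$ at scale $b$, and $g'(d)\in\cN(\eta)\Gamma$ for every $g'\in\mathcal F$, then after deleting at most $\Lambda_0^jD^5$ variables we have $\|y\|\le2^{-b}$.
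\end{lemma}

\begin{proof}
We use induction on $j$. Put $a=\lceil2b/D\rceil\le3b/D$, $B=2^a$ and $\mu=(1,B,\dots,B^{D-1})^\top$, so that $1+\|\mu\|\le2^{3b}$. Lemma~\ref{operations}(1) gives a $D\times D$ encoder $g_0$ of size $n$ that encodes $2^{-b}y\mu\mu^\top$ with error $2^{-4b}$. Place $g_0$ in $\mathcal F$.

For $0\le i\le2D-2$, let $z_i$ be $B^i2^{-b}y$ with its coefficients reduced modulo $1$ into $[-1/2,1/2)$. Then $g_0$ also encodes the Hankel matrix $Z$ with these entries, and Lemma~\ref{read} gives
\begin{equation}\label{start}
\|Z\|\le2^\Lambda(2^{-4b}+\eta)\le2^{-\min\{3b,D^2\}}.
\end{equation}
It is enough to reach the bound
\begin{equation}\label{goal}
\|Z\|\le2^{-a-2}.
\end{equation}
Indeed, $z_0=2^{-b}y$, and \eqref{goal} gives $\|Bz_i\|\le1/4$, so $z_{i+1}=Bz_i$ for $i<2D-2$. Hence $\|y\|\le2^bB^{-(2D-2)}\le2^{-b}$.

If $a+2\le D^2$, then \eqref{start} implies \eqref{goal}. This covers $j=0$. Otherwise $j\ge1$ and $\|Z\|\le2^{-D^2}$, and we improve this bound in stages. Put $p=16e$.

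Suppose we know $\|Z\|\le2^{-b'}$ for an integer $b'$ with $D^2\le b'\le a+1$. Since $b'\le4b/D$, the error of $g_0$ is at most $2^{-20b'}$. Lemma~\ref{trace} gives an encoder $g^+$ of degree $16e^2$ and size at most $6s^2(n+D)$. It encodes $\tr\tilde Z^p$ at scale $b^+$, where
$$\tilde Z=2^{b'}D^{-4}Z,\qquad b^+=\lfloor b'/(4p^4)\rfloor,\qquad D\le b^+\le D^2(D/4)^{j-1}.$$
The induction hypothesis applies to $g^+$ and $b^+$. Add the resulting family to $\mathcal F$. After deleting at most $\Lambda_0^{j-1}D^5$ variables we have $\|\tr\tilde Z^p\|\le2^{-b^+}$. By Lemma~\ref{positive}, after deleting at most $D^5$ more,
$$\|Z\|\le2^{-b'}D^4\,2^{\Lambda-b^+/(2p)}\le2^{-b''},\qquad b''=b'+\lceil b'/(10p^5)\rceil.$$

Starting from $b'=D^2$, we reach \eqref{goal} in at most $20p^5\log b\le20s^6\log k$ stages. The sequence of values $b'$ does not depend on $d$, so neither does $\mathcal F$. The number of indices is at most
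$$n+2D+(20s^6\log k)\cdot\Lambda_0^j\cdot7s^2(n+D)\le\Lambda_0^{j+1}(n+D),$$
and the number of deleted variables is at most $(40s^6\log k)\Lambda_0^{j-1}D^5\le\Lambda_0^jD^5$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{curve}]
Let $b=D^2(D/4)^m\ge D^{m+1}$. If $\|d\|\le2^{D^{m+1}}$, the encoder
$$\begin{pmatrix}1&2^{-2b}x\\0&1\end{pmatrix},$$
of degree $1$ and size $0$, encodes $y=2^{-b}d$ at scale $b$. Since $16^{2^m}\le s$ and $\Lambda_0^{m+1}\le D$, Lemma~\ref{iterate} applies with $j=m$. Let $g$ be the curve whose blocks are the members of $\mathcal F$. It has at most $D^2$ indices. If $g(d)\in\cN(\eta)\Gamma$, the same holds in each block. So $\|d\|\le1$ after deleting at most $\Lambda_0^mD^5$ variables. As $d$ is integral, it had at most $\Lambda_0^mD^5+1\le D^6$ nonzero coefficients.
\end{proof}

\section{Traces of Hankel matrices}\label{sec:hankel}

Only Lemma~\ref{positive} is left. At a real point, the trace of an even power of a symmetric matrix is nonnegative and controls the matrix. Multiplication in $\cA$ differs from ordinary multiplication by a correction that can be expressed as random noise. We find a point at which $Z$ is much larger than this noise.

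For a numerical matrix, let $\|\cdot\|_{\mathrm{op}}$ be the operator norm and $\|\cdot\|_p$ the Schatten norm, that is, the $\ell^p$ norm of the singular values. For a Hankel matrix $Z$, put $\hat z(\omega)=\sum_{j=0}^{2D-2}z_j\omega^j$.

\begin{lemma}\label{fourier}
Let $Z$ be a complex Hankel matrix. With $\omega$ ranging over the $2D$-th roots of unity,
$$\|Z\|_p^p\le\sum_\omega|\hat z(\omega)|^p,\qquad\max_\omega|\hat z(\omega)|\le(1+\log_2D)\|Z\|_{\mathrm{op}}.$$
\end{lemma}

\begin{proof}
Let $F_{\omega,i}=\omega^{-i}/\sqrt{2D}$ for $0\le i<D$. The columns of $F$ are orthonormal and $Z=F^\top\operatorname{diag}(\hat z)F$. This proves the first bound.

For a power of two $n\le D$, put $T_n(x)=\max\{0,1-|x-n|/n\}$. Let $u$ be the unit vector with $u_i=\omega^i/\sqrt n$ on the first $n$ coordinates and zeros elsewhere. Then $u^\top Zu=\sum_jT_n(j+1)z_j\omega^j$. Using the last $n$ coordinates replaces $T_n(x)$ by $T_n(2D-x)$. The second bound now follows from the identity
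$$T_D(x)+\frac12\sum_{n=1,2,4,\dots,D/2}\big(T_n(x)+T_n(2D-x)\big)=1\qquad(1\le x\le2D-1).$$
By symmetry and piecewise linearity it suffices to check this at powers of two $x\le D$, where the left side is $x/D+(1-x/D)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{positive}]
Let $\theta>0$ and $J=D^4$. Suppose there are pairwise disjoint sets $S_1,\dots,S_J$ such that each $t_{S_j}$ has a coefficient of absolute value at least $\theta$ in some entry of $Z$. We will show that
\begin{equation}\label{claim}
\theta^{2p}\le2^\Lambda\delta.
\end{equation}
This suffices. Choose $\theta\le2^\Lambda\delta^{1/(2p)}$ large enough to violate \eqref{claim}, and delete the variables of a maximal disjoint family. There are at most $eJ\le D^5$ of them, and afterwards $\|Z\|\le D^2k^s\theta$.

\smallskip
\emph{Step 1: rescaling the variables.} Let $c_S$ be the sum of the squares of the coefficients of $t_S$ in $z_0,\dots,z_{2D-2}$. For $\lambda\in(0,1]^V$ put
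$$\Psi(\lambda)=\sum_Sc_S\lambda_S^2,\qquad\Omega(\lambda)=\frac1J\sum_{i\in V}\log\lambda_i^{-2}.$$
Since the $S_j$ are disjoint, $\Psi\ge\theta^2\max_j\lambda_{S_j}^2\ge\theta^2\exp(-\Omega)$. So $\log\Psi+2\Omega\ge2\log\theta+\Omega$, and the left side attains a minimum on $(0,1]^V$. Its value at $(1,\dots,1)$ is at most $0$. At the minimum we therefore have $\Omega\le-2\log\theta$ and $\Psi\ge\theta^4$. Decreasing $\lambda_i$ cannot lower the minimum, so differentiating gives $\sum_{S\ni i}c_S\lambda_S^2\le2\Psi/J$ for each $i$.

The automorphism $t_i\mapsto\lambda_it_i$ of $\cA$ does not increase norms. Apply it to $Z$ and divide by $\sqrt\Psi$. Keeping the same notation, we now have
\begin{equation}\label{regular}
\sum_Sc_S=1,\qquad\sum_{S\ni i}c_S\le2D^{-4}\quad(i\in V),\qquad\|\tr Z^p\|\le\delta\theta^{-2p}.
\end{equation}
It remains to prove that $\|\tr Z^p\|\ge2^{-\Lambda}$.

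\smallskip
\emph{Step 2: a point where the derivatives are small.} Let $f_1,\dots,f_{4D}$ be the real and imaginary parts, taken coefficientwise, of the polynomials $\hat z(\omega)$. We regard them as ordinary multilinear polynomials, homogeneous of degree $e$. Put $\rho=D^{1/(8e)}$, so that $\rho^p=D^2$. With $|\cdot|$ the Euclidean norm on $\R^V$ and $\partial_S=\prod_{i\in S}\partial_i$, define
\begin{align*}
X(x)&=\max_l\max_{|v|\le\rho}f_l(x+v)^2,\\
Y(x)&=\max_l\max_{|v|\le\rho}\sum_{S\ne\varnothing}\big(\partial_Sf_l(x+v)\big)^2,\\
Y'(x)&=\max_{l,i}\sum_{S\ni i}\big(\partial_Sf_l(x)\big)^2.
\end{align*}
For a standard Gaussian vector $x$, we claim that
\begin{equation}\label{means}
\E X\ge1/2,\qquad\E Y'\le\Lambda/D,\qquad\E Y\le\Lambda\rho^{-2}\,\E X.
\end{equation}

By Parseval's identity, $\sum_l\E f_l(x)^2=2D$. This gives the first bound.

For the second, let $\iota_{l,i}$ be the sum of the squared coefficients of $f_l$ on monomials containing $t_i$. By \eqref{regular} and Parseval's identity, $\iota_{l,i}\le4D^{-3}$ and $\sum_{l,i}\iota_{l,i}=2De$. The random variable $\sum_{S\ni i}(\partial_Sf_l(x))^2$ has mean at most $2^e\iota_{l,i}$. By Theorem~\ref{hyper}(1), applied with exponent $4$ to each derivative, its $L^2$ norm is at most $6^e\iota_{l,i}$. Hence $\E Y'\le6^e(\sum\iota_{l,i}^2)^{1/2}\le\Lambda/D$.

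For the third, fix $1\le j\le e$ and take further independent standard Gaussian vectors $x_2,\dots,x_j$. In terms of directional derivatives,
$$\rho^2\sum_{|S|=j}\big(\partial_Sf_l(x+v)\big)^2\le\E_{x_2,\dots,x_j}\max_{|v'|\le\rho}\big(\partial_{v'}\partial_{x_2}\cdots\partial_{x_j}f_l(x+v)\big)^2.$$
The derivative on the right is obtained from
$$f_l(x+\alpha_0v+\alpha_1v'+\alpha_2x_2+\dots+\alpha_jx_j)$$
by setting $\alpha_0=1$ and taking the coefficient of $\alpha_1\cdots\alpha_j$. By Lagrange interpolation, its absolute value is at most $\Lambda$ times the largest absolute value of this polynomial on the grid $\{0,\frac1{2e},\frac2{2e},\dots,\frac12\}^{j+1}$. At a grid point the argument has the form $\sigma x'+v''$, where $1\le\sigma\le e$, $|v''|\le\rho$, and $x'$ is a standard Gaussian vector not depending on $l,v,v'$. By homogeneity the square of the value there is at most $\sigma^{2e}X(x')$. Summing over the at most $\Lambda$ grid points and over $j$ completes the proof of \eqref{means}.

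Let $\mathcal E$ be the event that $|x_i|\le\log k$ for all $i$. It fails with probability at most $2k\exp(-(\log k)^2/2)$, whereas $\E X^2\le k^{O(s)}$ and $s=o(\log k)$. By the Cauchy--Schwarz inequality, $\E[X1_{\mathcal E}]=(1-o(1))\E X$. Thus
$$\frac{X1_{\mathcal E}}{\E X}-\frac14\Big(1+\frac Y{\E Y}+\frac{Y'}{\E Y'}\Big)$$
has positive mean. Fix an $x$ at which it is positive. Then $\mathcal E$ holds, and
$$X\ge1/8,\qquad Y\le\Lambda\rho^{-2}X,\qquad Y'\le\Lambda X/D.$$

Choose $y=x+v$ attaining the maximum that defines $X$. We show that
\begin{equation}\label{noise}
\sum_{S\ne\varnothing}y_S^2\big(\partial_Sf_l(y)\big)^2\le\Lambda\rho^{-2}X\qquad\text{for every }l.
\end{equation}
At most $\rho^2$ indices $i$ have $|v_i|>1$. The sets $S$ avoiding them have $y_S^2\le\Lambda$, and contribute at most $\Lambda Y$. For the other sets we use $y_S^2\le\Lambda\rho^{2e}$. Taylor's formula $\partial_Sf_l(y)=\sum_{T\supseteq S}v_{T\setminus S}\,\partial_Tf_l(x)$ and the Cauchy--Schwarz inequality give $\sum_{S\ni i}(\partial_Sf_l(y))^2\le\Lambda\rho^{2e}Y'$ for each $i$. So these sets contribute at most $\Lambda\rho^{4e+2}X/D$. Since $\rho^{4e+4}\le D$, this proves \eqref{noise}.

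\smallskip
\emph{Step 3: evaluating the trace.} Let $\zeta_i=2\exp(\mathrm i\vartheta_i)$, where the angles $\vartheta_i$ are independent with density $(1+\cos\vartheta)/(2\pi)$. Then $\E\zeta_i=1$ and $\E\zeta_i^n=0$ for all $n\ge2$. Substituting $t_i=y_i\zeta_i$ in an ordinary polynomial and taking expectations therefore discards exactly the monomials that vanish in $\cA$. If $P$ is the multilinear polynomial representing $\tr Z^p\in\cA$, it follows that
$$P(y)=\E\tr\big(Z(y)+\Xi\big)^p,\qquad\Xi=Z\big((y_i\zeta_i)_i\big)-Z(y).$$

Put $\xi_i=\zeta_i-1$. These variables are independent, have mean zero, and satisfy $|\xi_i|\le3$. We have
$$\Delta_l:=f_l\big((y_i\zeta_i)_i\big)-f_l(y)=\sum_{S\ne\varnothing}y_S\,\partial_Sf_l(y)\,\xi_S.$$
By Jensen's inequality, replacing each $\xi_i$ by its difference with an independent copy does not decrease $\E|\Delta_l|^p$. The differences are symmetric and bounded by $6$, so we may multiply them by independent signs and apply Theorem~\ref{hyper}(1) to the signs. With \eqref{noise}, this gives
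$$\E|\Delta_l|^p\le\Lambda\rho^{-p}X^{p/2}=\Lambda D^{-2}X^{p/2}.$$
Both $\Xi$ and $Z(y)$ are Hankel matrices, so Lemma~\ref{fourier} yields
$$\E\|\Xi\|_p^p\le2^p\sum_l\E|\Delta_l|^p\le\Lambda D^{-1}X^{p/2},\qquad\|Z(y)\|_p^p\ge X^{p/2}/\Lambda.$$
As $\Lambda/D\le(4p)^{-p}$, we get $(\E\|\Xi\|_p^p)^{1/p}\le\|Z(y)\|_p/(4p)$.

The matrix $Z(y)$ is real symmetric and $p$ is even, so $\tr Z(y)^p=\|Z(y)\|_p^p$. Expanding the $p$-th power and using H\"older's inequality for Schatten norms and for expectations,
$$\big|P(y)-\|Z(y)\|_p^p\big|\le\Big(\big(1+\tfrac1{4p}\big)^p-1\Big)\|Z(y)\|_p^p\le\tfrac12\|Z(y)\|_p^p.$$
Since $X\ge1/8$, this gives $P(y)\ge1/\Lambda$. On the other hand, $|P(y)|\le(\rho+\log k)^{pe}\|P\|\le2^\Lambda\|P\|$. Hence $\|P\|\ge2^{-\Lambda}$, and \eqref{claim} follows from \eqref{regular}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLSW} J. Balogh, M. Lavrov, G. Shakan and A. Z. Wagner, \emph{Monochromatic Hilbert cubes and arithmetic progressions}, arXiv:1805.08938.

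\bibitem{Be} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946), 331--332.

\bibitem{BC} M. Ben-Or and R. Cleve, \emph{Computing algebraic formulas using a constant number of registers}, SIAM J. Comput. 21 (1992), 54--58.

\bibitem{CaFS} M. Campos, J. Fox and C. Schildkraut, \emph{A new lower bound for two-color van der Waerden numbers}, arXiv:2608.20824.

\bibitem{CGG} E. Chattopadhyay, J. Goodman and M. Gurumukhani, \emph{Extractors for polynomial sources over $\mathbb F_2$}, arXiv:2309.11019.

\bibitem{CFS} D. Conlon, J. Fox and B. Sudakov, \emph{Short proofs of some extremal results}, Combin. Probab. Comput. 23 (2014), 8--28.

\bibitem{ES} P. Erd\H os and J. Spencer, \emph{Monochromatic sumsets}, J. Combin. Theory Ser. A 50 (1989), 162--163.

\bibitem{FH} J. Fox and Z. Hunter, \emph{Three-color van der Waerden numbers grow super-exponentially}, arXiv:2606.02541.

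\bibitem{Gr} B. Green, \emph{New lower bounds for van der Waerden numbers}, Forum Math. Pi 10 (2022), e18.

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

\bibitem{He} N. Hegyv\'ari, \emph{On the dimension of the Hilbert cubes}, J. Number Theory 77 (1999), 326--330.

\bibitem{Hi} D. Hilbert, \emph{\"Uber die Irreducibilit\"at ganzer rationaler Functionen mit ganzzahligen Coefficienten}, J. Reine Angew. Math. 110 (1892), 104--129.

\bibitem{KKM} T. Kailath, S.-Y. Kung and M. Morf, \emph{Displacement ranks of matrices and linear equations}, J. Math. Anal. Appl. 68 (1979), 395--407.

\bibitem{MNV} R. Meka, O. Nguyen and V. Vu, \emph{Anti-concentration for polynomials of independent random variables}, Theory Comput. 12 (2016); arXiv:1507.00829.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

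\bibitem{OAI} OpenAI, \emph{Quantitative superexponential bounds for van der Waerden numbers}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Ra} R. A. Rankin, \emph{Sets of integers containing not more than a given number of terms in arithmetical progression}, Proc. Roy. Soc. Edinburgh Sect. A 65 (1960/61), 332--344.

\bibitem{Sz} E. Szemer\'edi, \emph{On sets of integers containing no four elements in arithmetic progression}, Acta Math. Acad. Sci. Hungar. 20 (1969), 89--104.

\end{thebibliography}

\end{document}
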